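# Finiteness of $c_2$-contractions of Calabi-Yau manifolds of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend to all dimensions two theorems of Oguiso and Sakurai on Calabi-Yau threefolds. In Section 1 we prove a finiteness theorem for smooth minimal models which needs neither abundance nor termination of flips. In Section 2 we determine the nef cone of a Calabi-Yau manifold covered by an abelian variety. In Section 3 we decompose divisors on the base of a fibration along a bounded tower. In Section 4 we bound the degree of a fibration with flat general fibre. In Section 5 we deduce that a strict Calabi-Yau manifold has only finitely many $c_2$-contractions, and in particular only finitely many abelian fibrations, up to automorphisms.

**Contents**

- §0. Introduction
- §1. Smooth minimal models and polytopes of effective classes
- §2. Calabi-Yau manifolds of Type A
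- §3. Structure of the base of a fibration
- §4. Fibrations with flat general fibre
- §5. Finiteness of $c_2$-contractions

## §0. Introduction

A *Calabi-Yau manifold* is a smooth complex projective variety $X$ of dimension $n\ge3$ with $K_X\sim0$ and $h^i(\mathcal O_X)=0$ for $0<i<n$. It is *strict* if its universal cover is again a Calabi-Yau manifold; for $n=3$ this means that $\pi_1(X)$ is finite. It is *of Type A* if it is an étale quotient of an abelian variety.

Oguiso and Sakurai showed that a threefold of Type A has Picard number $2$ or $3$ and a rational simplicial nef cone [OS, Theorem (0.1)]. The classification was completed in [HK]. In higher dimension, $n$ must be odd (see [Mo]) and the cone conjecture holds [MQ]. We begin with a more precise statement.

**Theorem (0.1).** *Let $X$ be a Calabi-Yau $n$-fold of Type A. Then its nef cone is simplicial and is spanned by semi-ample classes. Thus $X$ has exactly $2^{\rho(X)}-2$ non-trivial contractions. Moreover $2\le\rho(X)\le n$ and $h^1(T_X)\le\rho(X)$. The value $\rho(X)=n$ occurs for every odd $n\geq 3$.*

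Our main subject is their finiteness theorem.

**Theorem ([OS, Theorem (0.4)]).** *Up to isomorphism, a Calabi-Yau threefold has only finitely many $c_2$-contractions.*

Let $f:X\to W$ be a contraction, $D$ the pull-back of an ample divisor, and $H$ an ample divisor on $X$. We call $f$ a *$c_2$-contraction* if
$$(c_2(X)\cdot D^{j}\cdot H^{n-2-j})=0,\qquad j=\min\{\dim W,\,n-2\}.$$
For $n=3$ this is the definition of [OS]. By Miyaoka's semi-positivity of $c_2$, the condition does not depend on $D$ or $H$, and it follows from the same vanishing for any smaller $j$. So this is the weakest condition of its kind.

**Theorem (0.2).** *A strict Calabi-Yau manifold $X$ of any dimension has only finitely many $c_2$-contractions up to $\mathrm{Aut}(X)$. It also has only finitely many abelian fibrations up to $\mathrm{Aut}(X)$, elliptic fibrations included.*

The method also applies to arbitrary fibres. The *degree* of a fibration $f$ with general fibre $F$ is the least value of $(L^{\dim F}\cdot F)$ over all $f$-ample divisors $L$.

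**Theorem (0.3).** *Let $X$ be a strict Calabi-Yau manifold.*

1. *For every fibration $f:X\to W$, the stabiliser of $f$ in $\mathrm{Aut}(X)$ acts on $\mathrm{Nef}^+(W)$ with a rational polyhedral fundamental domain.*
2. *For every $v$, up to $\mathrm{Aut}(X)$ only finitely many contractions factor through a fibration of degree at most $v$.*

Let us compare these results with earlier work. Xu [Xu1] proved the finiteness of all fibre space structures in dimension three. In any dimension, Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] proved that abelian-fibred irreducible Calabi-Yau varieties are *birationally* bounded, extending [Gr].

To reach a biregular statement one must control the birational models of the base. Xu [Xu2] proved the cone conjecture for rationally connected klt Calabi-Yau pairs of dimension at most three, and in general assuming the existence of good minimal models. A proof of that assumption has been announced (see [Xu2, §1]). We do not use it. Its place is taken by Theorem (1.2), which exploits the fact that only smooth models of $X$ need to be counted.

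The passage from boundedness to finiteness goes back to Szendrői [Sz]. We use it in the form due to Serebrennikov [Se], together with boundedness theorems of Birkar, Jiang–Jiao–Zhu and Zhu. These results, some of them recent preprints, are stated in (3.1).

The cone conjecture predicts that *all* contractions are finite in number up to $\mathrm{Aut}(X)$. We do not prove this. By (0.3), its part concerning fibrations is equivalent to a bound, depending on $X$, on their degrees. We also leave open (0.2) for manifolds which are neither strict nor of Type A.

### Notation, Terminology and Convention

A *contraction* is a surjective morphism with connected fibres between normal projective varieties. It is a *fibration* if the base and the general fibre have positive dimension. A prime divisor is *vertical* if it does not dominate the base.

$N^1$ is the real Néron–Severi space, and $\mathrm{Nef}^+$ is the convex hull of the rational nef classes. A *Calabi-Yau pair* is a projective klt pair $(V,\Delta)$, with $\Delta\ge0$ rational and $K_V+\Delta\sim_{\mathbb Q}0$. A projective manifold is *flat* if it is $A/G$, where $A$ is an abelian variety and $G$ is a finite group acting freely and containing no non-zero translation.

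A *model* of $X$ is a birational map $X\dashrightarrow X'$ with $X'$ **smooth** projective and $K_{X'}\sim0$. It is an isomorphism in codimension one, so $N^1(X')=N^1(X)$. For a contraction $f:X'\to W$ we put
$$C_f=f^*\mathrm{Amp}(W)\subset N^1(X).$$
An *effective polyhedral cone* is a cone spanned by finitely many classes of effective divisors.

## §1. Smooth minimal models and polytopes of effective classes

In this section $X$ is any Calabi-Yau manifold.

**(1.1)** Let $E$ be a prime divisor over $X$. Its log discrepancy $a(E)$ is the same on all models. Let $\sigma_E$ be the asymptotic order of vanishing along $E$, defined on the pseudo-effective cone [Na, III.1]. It is non-negative, homogeneous and subadditive, and it vanishes on nef classes. Moreover $\sigma_E(Q)=\lim_{s\downarrow0}\sigma_E(Q+sB)$ for any big $B$.

Let $\sigma'_E$ be the same function on a model $X'$. Then $\sigma_E-\sigma'_E$ is linear. Indeed, it is the coefficient of $E$ in the difference of the two pull-backs to a common resolution.

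For a big rational class $B$, the definition and the subadditivity of asymptotic multiplier ideals [La, Chapter 11] give
$$\sigma_E(B)-a(E)\le\mathrm{ord}_E\,\mathcal J(\|B\|)\le\sigma_E(B).\tag{$*$}$$

**Theorem (1.2).** *Let $\Pi\subset N^1(X)$ be the convex hull of finitely many effective rational classes. As $X'$ runs through all models, the sets $\Pi\cap\mathrm{Nef}(X')$ form a finite collection of rational polytopes.*

We need two Lemmas. The stabilisation of ideals in the first is an idea of Hacon [Ha].

**Lemma (1.3).** *The functions $u_E=\sigma_E/a(E)$ are uniformly bounded and equicontinuous on $\Pi$.*

*Proof.* An effective divisor $G$ satisfies $\mathrm{ord}_EG\le a(E)/\mathrm{lct}(G)$. So by convexity $0\le u_E\le c$ on $\Pi$, with $c$ independent of $E$.

Fix $P\in\Pi$. For $0<s<1$, the set $(1-s)P+s\Pi$ is a neighbourhood of $P$ in $\Pi$. On it we have $u_E\le u_E(P)+sc$.

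For the opposite estimate fix an integer $m>0$. Choose rational classes $P_j\to P$ with $P_j-P$ and $P_j-P_{j+1}$ ample. The ideals $\mathcal J_j=\mathcal J(\|mP_j\|)$ decrease.

Take $H$ very ample and a divisor $M$ with $M-mP_1-nH$ ample. By Nadel vanishing and Mumford regularity, every $\mathcal J_j\otimes\mathcal O(M)$ is globally generated. Since $h^0(M)$ is finite, $\mathcal J_j$ is constant for $j\ge j_0$.

By $(*)$ we get $u_E(P_j)\le u_E(P_{j_0})+1/m$ for $j\ge j_0$. Hence $u_E(P)\le u_E(P_{j_0})+1/m$. For $Q$ near $P$ the class $P_{j_0}-Q$ is ample, and so
$$u_E(Q)\ge u_E(P_{j_0})\ge u_E(P)-1/m.\qquad\square$$

**Lemma (1.4).** *Let $B$ be a pseudo-effective class on a model $X'$ with $\sigma'_E(B)\le a(E)/(6n^2)$ for all $E$. Then every $B$-negative extremal ray $R$ of $\overline{NE}(X')$ contains a curve $C$ with $-1<(B\cdot C)<0$.*

*Proof.* Choose an ample class $H'$ such that $B+H'$ is rational and $B/2+H'$ is negative on $R$. Put $B'=5n(B+H')$.

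If $E$ is obtained by blowing up a point, then $a(E)=n$ and $\sigma'_E(B')\le5/6$. So $\mathcal J(\|B'\|)$ is trivial by $(*)$, and there is a klt pair $(X',\Delta)$ with $\Delta\equiv B'$.

By the cone theorem, $R$ contains a curve $C$ with
$$2n\ge-(\Delta\cdot C)>-\tfrac{5n}2(B\cdot C).\qquad\square$$

*Proof of (1.2).* On each model, small multiples of the divisors defining $\Pi$ are klt boundaries. So Shokurov's polytope theorem [Bi1, Proposition 3.2] gives two facts.

- The set $\Pi\cap\mathrm{Nef}(X')$ is a rational polytope.
- Let $Q_0$ be a nef point of a segment in $\Pi$, and let $Q_1$ be a sufficiently close point of that segment. Then $Q_0$ vanishes on every $Q_1$-negative extremal ray.

We prove finiteness by induction on $\dim\Pi$, the case of a point being clear. By compactness it suffices to treat a neighbourhood of each $P_0\in\Pi$.

Let $\Phi$ be the face containing $P_0$ in its relative interior. The $u_E$ are convex and uniformly bounded. Hence they have a common Lipschitz constant $\ell$ on a small ball around $P_0$ in $\Phi$. By Dirichlet's approximation theorem, this ball contains a point $P$ such that, for some integer $m>0$, the class $mP$ is integral and
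$$2\ell m\,|P-P_0|<1/(6n^2).$$

For $Q\in\Pi$ near the segment $[P,P_0]$ we have $2Q-P\in\Pi$. Put
$$\Psi_E(Q)=u_E(P)+u_E(2Q-P)-2u_E(Q).$$
On the segment, $\Psi_E\le2\ell|P-P_0|$. By (1.3), the segment has a neighbourhood $\mathcal N$ in $\Pi$ on which $m\Psi_E\le1/(6n^2)$ for all $E$. We take $\mathcal N$ to be a rational polytope. It does not depend on any model.

**Claim (1.5).** *If $Q\in\mathcal N$ is nef on $X'$ and vanishes on an extremal ray $R$, then $P$ vanishes on $R$.*

Since $\sigma'_E(Q)=0$ and $\sigma_E-\sigma'_E$ is linear,
$$\sigma'_E(P)+\sigma'_E(2Q-P)=a(E)\Psi_E(Q).$$
So (1.4) applies to both $mP$ and $m(2Q-P)$. On any curve in $R$ these two classes take opposite integral values. By (1.4) neither is negative on $R$. This proves the Claim.

Now let $Q\in\mathcal N\cap\mathrm{Nef}(X')$ with $Q\ne P$. Let $I$ be the intersection of $\mathcal N$ with the half-line from $P$ through $Q$. Suppose that $I\not\subset\mathrm{Nef}(X')$. Then the nef part of $I$ has an end point $Q_0\ne P$ which is a limit of non-nef points of $I$.

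By the second fact above, some extremal ray is orthogonal to $Q_0$ but not to all of $I$. This contradicts (1.5). Hence $I\subset\mathrm{Nef}(X')$.

It follows that $\mathcal N\cap\mathrm{Nef}(X')$ is either empty or the convex hull of $P$ and $\partial\mathcal N\cap\mathrm{Nef}(X')$. The induction hypothesis, applied to the proper faces of $\mathcal N$, finishes the proof. $\square$

**Corollary (1.6).** *Let $f$ run through the contractions of all models. An effective polyhedral cone $\Pi$ meets only finitely many of the cones $C_f$.*

*Proof.* By (1.2) the cones $\Pi\cap\mathrm{Nef}(X')$ are rational polyhedral and finite in number. Suppose that $f_i:X_i\to W_i$ $(i=1,2)$ give the same cone, and that classes $D_i\in C_{f_i}$ lie in the relative interior of the same face of it.

By the negativity lemma, a class nef on both $X_i$ has the same pull-back from both to a common resolution. So $D_1$ and $D_2$ vanish on the same curves there. Hence $W_1\simeq W_2$ compatibly with the $f_i$, and $C_{f_1}=C_{f_2}$. $\square$

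## §2. Calabi-Yau manifolds of Type A

*Proof of (0.1).* Write $X=A/G$, and decompose $V=H^0(A,\Omega_A^1)$ into irreducible representations $V_1,\dots,V_r$. Since the action is free, every $g\in G$ has the eigenvalue $1$ on $V$. Since $X$ is Calabi-Yau, $(\wedge^pV)^G=0$ for $0<p<n$.

For $V'=\bigoplus_{j\ne i}V_j$ we therefore have
$$\frac1{|G|}\sum_{g}\det(1-g\,|\,V')=\sum_p(-1)^p\dim(\wedge^pV')^G=1.$$
So some $g$ has the eigenvalue $1$ on $V_i$ and on no other $V_j$. Consequently no two of the $V_i$ are isomorphic, or even Galois conjugate.

Thus $V_i\oplus\overline V_i$ is the sum of all constituents of $H^1(A,\mathbb C)$ which are Galois conjugate to $V_i$. It is therefore a rational sub-Hodge structure, and defines a $G$-equivariant quotient $A\to A_i$. An ample divisor on $A_i/G$ pulls back to a semi-ample class $D_i$ on $X$.

The space $N^1(X)$ consists of the $G$-invariant Hermitian forms. By Schur's Lemma the $D_i$ form a basis of it. A form $\sum c_iD_i$ is semi-positive exactly when all $c_i\ge0$. This proves the assertions on the cone and gives $\rho(X)=r\le n$. Also
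$$h^1(T_X)=\dim\mathrm{Hom}_G(V,\overline V)\le r.$$

If $r=1$, then $H^1(A,\mathbb Q)$ is isotypic. But a compact flat manifold with isotypic rational holonomy representation is a torus [Lu]. Hence $r\ge2$.

The last assertion follows from the classical Hantzsche–Wendt construction. Let $n$ be odd, and let $\tau$ be a point of order two on an elliptic curve $E$. For $i\in\mathbb Z/n$, let $\beta_i$ act on $E^n$ by
$$z_i\mapsto z_i+\tau,\qquad z_{i+1}\mapsto-z_{i+1}+\tau,\qquad z_j\mapsto-z_j\ \text{ otherwise}.$$
These are commuting involutions with product $1$.

Each non-trivial element of the group they generate is $\prod_{i\in S}\beta_i$ for a proper subset $S$ of odd cardinality. It translates $z_j$ by $\tau$ whenever $j\in S$ and $j-1\notin S$, so it acts freely. The only invariant holomorphic forms have degree $0$ or $n$, and $r=n$. $\square$

## §3. Structure of the base of a fibration

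From now on $X$ is a strict Calabi-Yau $n$-fold.

**Summary (3.1).** Let $(V,\Delta)$ be a Calabi-Yau pair of dimension at most $n$, and $g:V\to Z$ a contraction with $\dim Z<\dim V$. For a prime divisor $\Sigma$ over $Z$, let $t_\Sigma$ be the log canonical threshold of its pull-back over its generic point, computed on a crepant birational model. The canonical bundle formula reads
$$K_Z+B+M\sim_{\mathbb Q}0,\qquad B=\sum_{\Sigma\subset Z}(1-t_\Sigma)\Sigma\ge0,$$
with $M$ pseudo-effective. We use the following results.

**(a)** We have $\inf t_\Sigma>0$. If all $t_\Sigma\ge\epsilon$, where $\epsilon\le1$, there is a Calabi-Yau pair $(Z,\Delta_Z)$ in which each $\Sigma$ has log discrepancy between $\epsilon/2$ and $t_\Sigma$. This follows from [Am, Theorems 3.3, 4.1], since the moduli part is nef and abundant on a high model.

**(b)** If $(V,\Delta)$ is $\epsilon$-lc and $-K_V$ is big over $Z$, then all $t_\Sigma\ge\delta(n,\epsilon)>0$ [Bi4, Theorem 1.1].

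**(c)** Suppose that $\Delta=0$, that $K_V\sim0$, and that the general fibre is smooth with middle Betti number at most $\beta$. Then all $t_\Sigma$ and all non-zero coefficients of $B$ are at least $\epsilon(n,\beta)>0$. Indeed, the moduli part has bounded denominator [FM, Theorem 3.1], the coefficients of $B$ lie in a fixed DCC set [HMX], and [Bi2, Lemma 2.48] applies.

**(d)** Let $(V,\Delta)$ be $\epsilon$-lc, and let $H_Z$ be very ample of degree at most $r$. Assume one of the following:

- $-K_V$ is big over $Z$ [Bi3, Theorem 2.3];
- $\Delta=0$, and some $g$-ample integral $\mathbb Q$-Cartier divisor has volume at most $v$ on the general fibre ([Zh, Main Theorem], improving [JJZ]).

Then $V$ has a very ample divisor $\Theta$ such that $\Theta^{\dim V}$ and $\Theta^{\dim V-1}\cdot g^*H_Z$ are bounded in terms of $n,\epsilon,r,v$.

**(e)** Consider projective varieties $V$ birational to $X$, with canonical singularities and $K_V\sim0$, together with the numerical class of a very ample divisor of bounded degree. There are finitely many such pairs up to isomorphism [Se, Theorems B, C].

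We call a dominant rational map $V\dashrightarrow Z$ *tight* if the images of the vertical prime divisors of $V$ are exactly the prime divisors of $Z$. Weil divisors pull back under tight maps, and a composite of tight maps is tight. The next Lemma is a variant of constructions in [BDS] and [FHS].

**Lemma (3.2).** *In (3.1), let $V$ be $\mathbb Q$-factorial.*

1. *Let $Z'$ be a normal projective variety birational to $Z$, each of whose prime divisors is the image of a prime divisor of $V$. Then some small $\mathbb Q$-factorial modification $V'$ of $V$ maps to $Z'$ by a morphism. If $V$ is smooth and $\Delta=0$, we may take $V'=V$ over a dense open subset of $Z$.*
2. *There is a birational morphism $Z^\sharp\to Z$, with $Z^\sharp$ $\mathbb Q$-factorial, such that $V\dashrightarrow Z^\sharp$ is tight.*

*Proof.* (1) Take a log resolution $\tilde V$ mapping to $Z'$. Give its exceptional divisors coefficients close to $1$. We obtain a klt pair with $K_{\tilde V}+\tilde\Delta\sim_{\mathbb Q}E\ge0$, where $\mathrm{Supp}\,E$ is the whole exceptional divisor.

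Over a dense open subset of $Z'$, the variety $V$ is a good minimal model of this pair. By [HX, Theorem 1.1], a minimal model program over $Z'$ ends with a good minimal model $V'$. It contracts only components of $E$.

The image of $E$ on $V'$ is vertical and semi-ample over $Z'$. So it is the pull-back of an effective divisor $E''$ on a birational model $Z''\to Z'$, with $E''$ ample over $Z'$. By hypothesis $E''$ is exceptional over $Z'$. It is then zero by the negativity lemma. Hence $V\dashrightarrow V'$ is small.

If $V$ is smooth and $\Delta=0$, all steps can be taken trivial over a dense open subset.

(2) Finitely many prime divisors of $V$ have image of codimension at least two. Each induces a divisor $\Sigma$ over $Z$ with $t_\Sigma\le1$. By (3.1)(a) and [BCHM, Corollary 1.4.3] we can extract exactly these $\Sigma$. $\square$

**Definition (3.3).** Let $h:X\dashrightarrow Y$ be dominant with irreducible general fibre. A prime divisor of $X$ is *degenerate* for $h$ in either of two cases: its image has codimension at least two, or its image is a divisor which is also the image of another prime divisor. There are finitely many degenerate divisors.

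Suppose that $h$ becomes a tight map $h^\sharp$ on a birational model $Y^\sharp$ of $Y$. We then put $\kappa(h)=-(h^\sharp)^*K_{Y^\sharp}$. This class depends only on $h$, since $Y^\sharp$ is unique in codimension one.

Towers of Fano type fibrations are used in [BDS] and [Bi4] to bound bases. We choose the tower according to a given divisor.

**Proposition (3.4).** *Let $f:X\to W$ be a fibration whose general fibre has middle Betti number at most $\beta$, and let $D\in C_f$. There are a small $\mathbb Q$-factorial modification $\bar X$ of $X$ and contractions*
$$\bar X\to\bar Y_1\to\dots\to\bar Y_s\to\mathrm{pt},\qquad s<n,$$
*with the following properties. Here $\bar h_i:X\dashrightarrow\bar Y_i$ are the induced maps and $c=c(n,\beta)$.*

1. *$\bar X\to\bar Y_1$ coincides with $f$ over dense open subsets of the bases.*
2. *$\bar Y_i$ has a very ample divisor $H_i$ of degree at most $c$, and $cH_i$ minus the pull-back of $H_{i+1}$ is big.*
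3. *The classes $\kappa(\bar h_i)$ are defined and effective. The class $D$ is a non-negative combination of them and of the degenerate divisors of the $\bar h_i$.*

*Proof.* We construct $\mathbb Q$-factorial $\epsilon_i$-lc Calabi-Yau pairs $(Y_i,\Delta_i)$, tight maps $h_i:X\dashrightarrow Y_i$, and big $\mathbb R$-divisors $N_i$ on $Y_i$. The $\epsilon_i$ depend only on $n$ and $\beta$. We start with $Y_1=W^\sharp$ and $h_1^*N_1=D$, using (3.2) and (3.1)(a),(c).

Suppose that $k=\dim Y_i>0$. We first show that $\Delta_i\ne0$. Otherwise $mK_{Y_i}\sim0$ for some $m$. By tightness, a generator pulls back to a section of $(\Omega_X^k)^{\otimes m}$ which is regular in codimension one, hence regular. By the Bochner principle it has no zeros. On the universal cover it is then the $m$-th power of a holomorphic $k$-form. This contradicts strictness.

So there is a largest $t_i>0$ such that $N_i-t_i\Delta_i$ is pseudo-effective. For small $\eta>0$,
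$$\eta(N_i-t_i\Delta_i)\sim_{\mathbb R}K_{Y_i}+(1-\eta t_i)\Delta_i+\eta N_i$$
is the log canonical class of a klt pair with big boundary. By [BCHM] it has a good minimal model $Y^+$, with ample model $Y^+\to Z$. It is not big, so $\dim Z<k$. On the general fibre we have $-t_iK_{Y^+}\equiv N_i$, which is big.

Extract from $Y^+$ those contracted divisors of $Y_i$ which are vertical over $Z$. Then apply (3.2)(2) and (3.2)(1). We obtain a tight contraction $V_i\to Y_{i+1}$, with $Y_{i+1}$ birational to $Z$ and $-K_{V_i}$ big over $Y_{i+1}$.

The birational contraction $Y_i\dashrightarrow V_i$ contracts only horizontal divisors. Hence $g_i:Y_i\dashrightarrow Y_{i+1}$ is tight, and so is $h_{i+1}=g_ih_i$. The image of $\Delta_i$ makes $V_i$ an $\epsilon_i$-lc Calabi-Yau pair, and (3.1)(a),(b) provide $\Delta_{i+1}$. Moreover
$$N_i\sim_{\mathbb R}t_i\Delta_i+E_i+g_i^*N_{i+1},$$
where $N_{i+1}$ is big and $E_i\ge0$ is contracted in $Y^+$.

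If a vertical component of $E_i$ is the only prime divisor over its image, it is a multiple of a pull-back. We absorb it into $N_{i+1}$. The process stops when $Y_{s+1}$ is a point, and gives
$$D=\sum_i\left(t_i\,h_i^*\Delta_i+h_i^*E_i\right).$$

Now work upwards from $\bar Y_{s+1}=\mathrm{pt}$. Suppose that $\bar Y_{i+1}$ is a birational contraction of $Y_{i+1}$. By (3.2)(1), a small modification $\bar Y_i$ of $V_i$ maps to $\bar Y_{i+1}$. Likewise we obtain $\bar X\to\bar Y_1$ satisfying (1). Assertion (2) follows by descending induction from (3.1)(d) and Siu's bigness criterion.

Finally, $h_i^*\Delta_i\equiv\kappa(\bar h_i)$. A prime divisor of $X$ over a horizontal component of $E_i$ is degenerate for $\bar h_i$, because that component is contracted in $\bar Y_i$. A prime divisor over a vertical component is degenerate for $\bar h_{i+1}$. This proves (3). $\square$

The *generic degree* of a fibration is the least value of $(L^{\dim F}\cdot F)$ over the divisors $L$ on $X$ which are ample on the general fibre $F$.

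**Corollary (3.5).** *For each $v$ there is an effective polyhedral cone $\Pi$ such that $C_f\subset\mathrm{Bir}(X)\cdot\Pi$ for every fibration $f$ of $X$ of generic degree at most $v$. These cones $C_f$ lie in finitely many $\mathrm{Bir}(X)$-orbits.*

*Proof.* The fibres are bounded by the Kollár–Matsusaka theorem, so (3.4) applies with $\beta=\beta(n,v)$. Take $D\in C_f$ and its tower. Let $V\to\bar Y_1$ be the relative ample model of a divisor realising the generic degree [BCHM].

By (3.1)(d), $V$ has a very ample divisor $\Theta$ of bounded degree for which the pull-back of $H_1$ has bounded degree. By (3.4)(2) the same holds for the pull-backs of all $H_i$.

By (3.1)(e) there are finitely many pairs $(V,\Theta)$. Each carries finitely many integral nef classes of bounded degree, and the pull-back of $H_i$ determines $V\to\bar Y_i$. So there are finitely many systems $(\bar h_1,\dots,\bar h_s)$ modulo $\mathrm{Bir}(X)$.

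Let $\Pi$ be spanned by the classes in (3.4)(3) for a set of representatives. This proves the first assertion. The second follows from (1.6). $\square$

## §4. Fibrations with flat general fibre

**Theorem (4.1).** *A fibration of a strict Calabi-Yau $n$-fold with flat general fibre has generic degree bounded in terms of $n$.*

For abelian fibres this follows from [EFGMS]. The use of Zarhin's trick in Step 1 is taken from there. Step 4 is an argument of Ogg–Shafarevich type, as in [Gr].

*Proof.* Write $F=A/G$, $d=\dim F$ and $\Lambda=H_1(A,\mathbb Z)$. The order of $G\subset\mathrm{GL}(\Lambda)$ and the Betti numbers of $F$ are bounded.

By (3.4) we may replace the fibration by $f:\bar X\to Y$, where $Y$ is embedded with bounded degree. Then $-K_Y\equiv B+M$ has bounded degree. By (3.1)(c), so do $M$ and $\mathrm{Supp}\,B$.

Let $U\subset Y_{\mathrm{reg}}$ be the open set over which $f$ is smooth, and put $X_U=f^{-1}(U)$. For $x\in X_U$, the fibre through $x$ has a pointed cover belonging to the characteristic subgroup $\Lambda\subset\pi_1(F)$. This cover is an abelian variety $\mathcal A_x$.

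The $\mathcal A_x$ form a polarisable abelian scheme $\mathcal A$ over $X_U$, and the covering maps give a morphism $e:\mathcal A\to X_U$. Let $\Gamma\subset\mathrm{GL}(\Lambda)$ be the monodromy group of $\mathcal A$. It contains $G$ as a normal subgroup, and $\pi_1(U)$ surjects onto $\Gamma/G$.

*Step 1. The period map.* The kernel $\Gamma(3)$ of $\Gamma\to\mathrm{GL}(\Lambda/3\Lambda)$ is torsion free, so it meets $G$ trivially. Let $U_1\to U$ be the cover with group $\Gamma/G\Gamma(3)$. Let $\nu:Y_1\to Y$ be the normalisation in it. Its degree is bounded.

The level-three moduli map of $\mathcal A$ is constant on connected components of fibres. It therefore gives an abelian scheme $\mathcal A_1$ over $U_1$, with monodromy group $G\Gamma(3)/G=\Gamma(3)$.

By Zarhin's trick, $(\mathcal A_1\times\mathcal A_1^\vee)^4$ is principally polarised. We obtain a rational map $\Phi$ from $Y_1$ to the Satake compactification of the moduli space of dimension-$8d$ principally polarised abelian varieties with level three. Let $\lambda$ be the Hodge line bundle there, which is ample [FC, V.2]. The moduli part is the extended Hodge bundle of top forms, so
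$$\Phi^*\lambda\sim_{\mathbb Q}8\nu^*M.$$

Choose a modular form of bounded weight which vanishes on the boundary but not identically on $\Phi(Y_1)$. Its zero divisor on $Y_1$ has bounded degree. Let $\Sigma_0\subset Y$ be the union of the image of this divisor, $\mathrm{Supp}\,B$, $\mathrm{Sing}\,Y$ and a hyperplane section. Put $Y^0=Y\setminus\Sigma_0$. The pairs $(Y,\Sigma_0)$ form a bounded family.

*Step 2. $Y^0\setminus U$ has codimension at least two.* Restrict $f$ to a general curve germ transversal to a prime divisor of $Y^0$.

After a finite base change the family has a section, and $\mathcal A$ has good reduction along it, by the choice of $\Sigma_0$. The action of $G$ extends to the abelian scheme. It remains free, because fixed loci are smooth and proper over the germ. The quotient $\mathcal F$ is a smooth family with trivial canonical bundle and without rational curves.

The divisor is not in $\mathrm{Supp}\,B$. So the original central fibre is reduced, and forms a log canonical pair with the total space. Hence the base-changed total space $X''$ is normal and canonical, with trivial canonical bundle.

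The birational map $X''\dashrightarrow\mathcal F$ is a morphism, since the fibres of a resolution of $X''$ are rationally chain connected [HM]. It is crepant and its target is smooth, so it is an isomorphism. Thus the original central fibre is smooth.

We replace $U$ by $U\cap Y^0$. Then $U$ and $Y^0$ have the same fundamental group, and the same $H^1$ and $H^2$ with local coefficients.

*Step 3. The monodromy.* The covers $Y_1\to Y$ have bounded degree and are étale over $Y^0$. The maps $\Phi$ are given by linear systems of bounded degree. So these data form a bounded family.

By generic topological triviality, there are finitely many possibilities for the following: the group $\pi_1(U)$, the loops around the components of $\Sigma_0$, the homotopy type of $Y^0$, the subgroup $\pi_1(U_1)$, and its representation on $(\Lambda\oplus\Lambda^\vee)^4$. Fix one possibility.

Generate $\Gamma$ by the elements of $G$ and by lifts of fixed generators of $\pi_1(U)$. This gives a representation $\rho$ on $\Lambda$ of a free group of bounded rank. It is semi-simple over $\mathbb Q$, because the action of $\Gamma(3)$ is [De, 4.2].

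Put $q=|\mathrm{GL}(\Lambda/3\Lambda)|$. For each word $w$, the matrix $\rho(w)^q$ is the monodromy of an element of $\pi_1(U_1)$ determined by $w$. So $\mathrm{tr}\,\rho(w)$ has finitely many possible values.

A semi-simple representation of given dimension is determined by its traces on a fixed finite set of words. By the Jordan–Zassenhaus theorem there are then finitely many $\rho$ up to $\mathrm{GL}(\Lambda)$.

We draw two conclusions. First, $\mathcal H=R^1f_*\mathbb Z$ lies between $|G|(\Lambda^\vee)^G$ and $(\Lambda^\vee)^G$. So there are finitely many possibilities for this local system.

Secondly, consider
$$I=(\wedge^2\Lambda^\vee)^\Gamma.$$
By the invariant cycle theorem and $h^2(\mathcal O_X)=0$, the space $I_{\mathbb R}$ is the image of $N^1(X)$. It therefore consists of Hermitian forms. The positive definite ones form a connected component of $\{\alpha^d\ne0\}$. This set has finitely many components, and each contains an integral point.

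Hence $I$ contains an ample class $\alpha_A$ of bounded degree. Its push-forward $\alpha\in H^2(F,\mathbb Z)$ is ample, monodromy invariant and of bounded degree.

*Step 4. Lifting $\alpha$.* Let $P=\mathrm{Pic}^0(X_U/U)$; its lattice is $\mathcal H$. The line bundles of class $\alpha$ form a $P$-torsor $\tau\in H^1_{\text{ét}}(U,P)$. It has finite order, since a multiple of $\alpha$ comes from $X$. We bound this order, freely replacing $\tau$ by bounded multiples.

By the Kummer sequence, $\tau$ comes from $H^1(U,\mathcal H\otimes\mathbb Q/\mathbb Z)$. The torsion of $H^2(U,\mathcal H)$ is bounded by Steps 2 and 3. So we may assume that $\tau$ is the image of some $\xi\in H^1(U,\mathcal H_{\mathbb Q})$.

Let $C\subset Y$ be a general linear curve section, and put $C^0=C\cap U$. For $p\in C\setminus C^0$, let $K_p$ be the completed local field.

By (3.1)(c) the components of the fibre over $p$ have bounded multiplicity. So the fibre over $K_p$ has a point $x$ over an extension of bounded degree. Over that extension, the Poincaré bundle provides a line bundle of class $2\alpha_A$ on $\mathcal A_x$. Its norm has class $2\alpha$. Hence a bounded multiple of $\tau$ is trivial over every $K_p$.

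The identity component of the Néron model gives a divisible subgroup of finite index in $P(K_p)$. So $P(K_p)\otimes\mathbb Q/\mathbb Z=0$, and $H^1(K_p,P_{\mathrm{tors}})\to H^1(K_p,P)$ is injective. We may thus assume that $\xi$ is integral on each punctured disc $\Delta_p^*$.

By Step 3 there are finitely many possibilities for the map
$$r:H^1(U,\mathcal H)\to\bigoplus_pH^1(\Delta_p^*,\mathcal H).$$
So a bounded multiple of $\xi$ is the sum of an integral class and an element of $\ker r_{\mathbb Q}$. Integral classes do not affect $\tau$. We may therefore assume that $r(\xi)=0$.

Lift $\xi$ to $\tilde\xi\in H^2(X_U,\mathbb Q)$ by the Leray spectral sequence. The curve $C^0$ is affine and $r(\xi)=0$. So the local invariant cycle theorem shows that $\tilde\xi|_{f^{-1}(C^0)}$ extends to a smooth compactification. It thus has weight two.

By strictness of the weight filtration, some class on a smooth compactification of $X_U$ has the same restriction to $f^{-1}(C^0)$. Since $h^2(\mathcal O_X)=0$, it is the class of a $\mathbb Q$-divisor. This divisor is numerically trivial on $F$.

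A multiple of it defines a section $s$ of $P$. The class of $s$ in $H^1(U,\mathcal H_{\mathbb Q})$ agrees with some non-zero multiple $l\xi$ on $C^0$. It then agrees with $l\xi$ on $U$, because $\pi_1(C^0)\to\pi_1(U)$ is surjective. So $\xi$ maps to the Kummer class of $s\otimes\frac1l$, and $\tau=0$.

Thus a bounded multiple $\alpha'$ of $\alpha$ is represented by a rational point of the Picard scheme of the generic fibre. Its linear system is a Severi–Brauer variety of dimension $\chi-1$, where $\chi=\alpha'^d/d!$. The Brauer obstruction is therefore killed by $\chi$. Hence $\chi\alpha'$ is the class of a divisor on $X$. $\square$

## §5. Finiteness of $c_2$-contractions

We first treat birational contractions.

**Lemma (5.1).** *The cones $C_f$ of the birational $c_2$-contractions $f:X\to W$ lie in finitely many $\mathrm{Bir}(X)$-orbits.*

*Proof.* The variety $W$ is canonical and $K_W\sim0$. We argue as in [SW]. Take $D=f^*H_W$ with $H_W$ very ample. A general linear surface section of $W$ has only Du Val points $p$, and
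$$c_2(X)\cdot D^{n-2}=\hat c_2(W)\cdot H_W^{n-2}+\sum_p\left(e_p-\frac1{|G_p|}\right).$$
Here $\hat c_2$ is the orbifold Chern class, $e_p\ge2$ is the Euler number of the exceptional curve, and $G_p$ is the local group.

The first term is non-negative by generic semi-positivity. So it vanishes, and $W$ is smooth in codimension two. By [GKP, Theorem 1.17], $W=A/G$ for an abelian variety $A$ and a finite group $G$. We may assume that $G$ contains no non-zero translation.

There are finitely many conjugacy classes of finite subgroups of $\mathrm{GL}_{2n}(\mathbb Z)$. Also $H^2(A,\mathbb Q)^G\subset H^2(X,\mathbb Q)$ has type $(1,1)$. As in Step 3 above, $A$ has an invariant ample class of bounded degree.

Taking norms, we obtain an ample Cartier divisor of bounded degree on $W$. A bounded multiple of it is very ample, by Kollár's effective base point freeness. By (3.1)(e) there are finitely many $W$ up to isomorphism. An isomorphism between two of them induces an element of $\mathrm{Bir}(X)$ matching the two cones. $\square$

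It remains to pass from $\mathrm{Bir}(X)$ to $\mathrm{Aut}(X)$. The use of translations in the next proof follows Kawamata [Ka].

**Proposition (5.2).** *Let $f:X\to W$ be birational or have flat general fibre. Then the models of $X$ on which $f$ is a morphism form finitely many orbits under $\mathrm{Bir}(X/W)$.*

*Proof.* Let $\mathcal V\subset N^1(X)$ be the span of the vertical divisors. We first prove:

**Claim (5.3).** *There is an effective polyhedral cone $\Pi_1$ such that every big class can be moved into $\Pi_1+\mathcal V$ by $\mathrm{Bir}(X/W)$.*

If $f$ is birational, then $\mathcal V=N^1(X)$ and there is nothing to prove. Otherwise we use the notation of §4 over a small open set $U\subset W$. Put $K=\mathbb C(W)$, and let $X_K$ be the generic fibre.

Choose an étale multisection of $X_U\to U$. Its preimage under $e$ meets each $\mathcal A_x$ in $l$ points. Let $\mu(x)\in\mathcal A_x$ be the negative of their sum. On the cover $A$ of a fibre, $\mu$ is an affine map with linear part $l$.

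For $\varphi\in R=\mathrm{End}(\mathcal A)$, the self-map $x\mapsto e(\varphi\mu(x))$ of $X_U$ has linear part $1+l\varphi$. Hence the units of $R$ congruent to $1$ modulo $l$ are induced by elements of $\mathrm{Bir}(X/W)$. They form a subgroup of finite index in $R^\times$.

The ample cone in $I_{\mathbb R}$ is the cone of positive Rosati-symmetric elements of $R_{\mathbb R}$. We apply reduction theory for self-dual homogeneous cones ([AMRT, Chapter II], as in [PS]). It gives finitely many nef classes $\alpha_j\in I$ such that the translates of $\sum\mathbb R_{\ge0}\alpha_j$ by these units cover the ample cone.

The symmetric line bundle of class $2\alpha_j$ on $\mathcal A$ is fibrewise semi-ample. So is its pull-back by $\mu$. Hence there are effective divisors $L_j$ on $X$ restricting to positive multiples of the $\alpha_j$.

Let $H'$ be a big class. Its restriction $\alpha$ to $F$ is big, hence ample. After moving $H'$, we have $\alpha=\sum c_jL_j|_F$ with $c_j\ge0$.

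Put $T=\mathrm{Aut}^0(X_K)$. A point $a\in T(K)$ acts on $\mathrm{Pic}(X_K)_{\mathbb R}=N^1(X)/\mathcal V$ by
$$a^*L=L+\phi_L(a),$$
where $\phi_L\in\mathrm{Hom}(T,P)_{\mathbb R}$ depends linearly on $L|_F$. Since $\alpha$ is ample, $\phi_\alpha$ is invertible. So it identifies $T(K)_{\mathbb R}$ with the finite-dimensional space
$$P(K)_{\mathbb R}=\ker\left(\mathrm{Pic}(X_K)_{\mathbb R}\to I_{\mathbb R}\right).$$
Thus $H'=\sum c_jL_j+\phi_\alpha(y)$ modulo $\mathcal V$, for some $y\in T(K)_{\mathbb R}$.

Fix a basis of $T(K)_{\mathbb R}$ consisting of points of $T(K)$. After a translation, $y$ lies in the unit cube of this basis. Write $y=\sum\theta_aa$ as a convex combination of the vertices. Then
$$H'=\sum_{j,a}c_j\theta_a\,a^*L_j\quad\text{modulo }\mathcal V.$$
So the finitely many divisors $a^*L_j$ span the required cone. This proves the Claim.

Fix an integral class $D\in C_f$. Choose finitely many vertical prime divisors spanning $\mathcal V$. Enlarge this set so that it consists of all components of an effective divisor whose class is a multiple of $D$. Let $\Pi$ be spanned by these components and $\Pi_1$.

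Let $X'$ be a model over $W$, and $H'$ an ample class on it. By (5.3) we have $gH'+mD\in\Pi$ for some $g\in\mathrm{Bir}(X/W)$ and all large $m$. This class is ample on the translated model. By (1.6), applied to identity maps, only finitely many models have an ample class in $\Pi$. $\square$

*Proof of (0.2).* Let $f$ be a $c_2$-contraction or an abelian fibration, with $\dim W>0$.

If $\dim W\le n-2$, the general fibre $F$ has $K_F\sim0$ and $c_2(F)\cdot H^{\dim F-2}=0$. So $F$ is flat by Yau's theorem. If $\dim W=n-1$, then $F$ is an elliptic curve. By (4.1), (3.5) and (5.1), the cones $C_f$ lie in finitely many $\mathrm{Bir}(X)$-orbits.

Fix one such $f:X\to W$. Suppose that $f_1:X\to W_1$ satisfies $gC_{f_1}=C_f$ with $g\in\mathrm{Bir}(X)$. Then $g$ identifies $W_1$ with $W$ and exhibits $f_1$ as a model of $X$ over $W$. By (5.2) there are finitely many such $f_1$ up to isomorphism of contractions, that is, up to $\mathrm{Aut}(X)$. $\square$

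*Proof of (0.3).* We first record a consequence of (3.1)(d),(e).

$(**)$ Let $f$ run through fibrations of $X$ of bounded degree, and $H_W$ through very ample divisors of bounded degree on their bases. Then the classes $f^*H_W$ lie in finitely many $\mathrm{Aut}(X)$-orbits.

(1) Let $\Gamma_1$ and $\Gamma_0$ be the images in $\mathrm{GL}(N^1(W))$ of the stabilisers of $C_f$ in $\mathrm{Bir}(X)$ and in $\mathrm{Aut}(X)$. Both act through automorphisms of $W$.

By $(**)$, the $\Gamma_1$-orbit of a very ample class splits into finitely many $\Gamma_0$-orbits. The stabiliser of an ample class in $\Gamma_1$ is finite. Hence $\Gamma_0$ has finite index in $\Gamma_1$.

Take $\Pi$ as in (3.5). By (1.6), only finitely many translates $g_1C_f,\dots,g_rC_f$ meet $\Pi$. By (1.2) the cones $g_j^{-1}\Pi\cap f^*\mathrm{Nef}(W)$ are rational polyhedral. Their $\Gamma_1$-translates cover $C_f$.

So the $\Gamma_0$-translates of a single rational polyhedral subcone of $\mathrm{Nef}(W)$ cover $\mathrm{Amp}(W)$. By [Lo, Proposition 4.1, Application 4.14], this implies the existence of a rational polyhedral fundamental domain on $\mathrm{Nef}^+(W)$.

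(2) By (3.5), the fibrations of degree at most $v$ have finitely many bases up to isomorphism. By $(**)$ they are therefore finite in number up to $\mathrm{Aut}(X)$.

Fix one of them. Up to its stabiliser, every contraction of its base is given by a class in the fundamental domain of (1). Two semi-ample classes in the relative interior of the same face give the same contraction. Since there are finitely many faces, the proof is complete. $\square$
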